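\documentclass{article}

\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HH}{\operatorname{HH}}

\title{The isomorphism problem for group algebras of $PSL_n(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $PSL_n(\ZZ)$, for $n\geq 3$, is determined among all groups by its group algebra over any field of characteristic zero. The isomorphism of algebras is not required to respect an involution or a trace. We also show that a group with the same group algebra as a finite index subgroup of $PSL_n(\ZZ)$ is again isomorphic to such a subgroup, and that the torsion-free principal congruence subgroups are determined by their integral group rings. The proofs rest on Weiss' criterion for permutation lattices.
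\end{abstract}

\section{Introduction}

Let $R$ be a commutative ring and $\Gamma$ a group. A \emph{group basis} of $R\Gamma$ is a group of units of augmentation one that is also an $R$-basis. Every group $H$ with $RH\cong R\Gamma$ as $R$-algebras is isomorphic to a group basis, and the isomorphism problem asks whether $H\cong\Gamma$. The answer is positive for finite $p$-groups over $\ZZ_p$~\cite{rs87,we88}, and negative for finite groups in general over $\ZZ$~\cite{he01}. For infinite groups the standard method, going back to~\cite{hi40}, is to show that all units are trivial, as happens for left-orderable groups over a domain. This method is not available for $PSL_n(\ZZ)$ with $n\geq 3$. Its torsion elements give rise to nontrivial units, and no subgroup of finite index is left-orderable~\cite{wi94}. Nor does the absence of torsion guarantee that units are trivial~\cite{ga21,ga23}.

In this article we settle the problem for $PSL_n(\ZZ)$ in characteristic zero. We know of no earlier solution for a lattice in a simple Lie group of higher rank. The closest result is the recently announced rigidity theorem for the von Neumann algebras of such lattices, discussed in Remark~\ref{rem:connes}.

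The strategy is taken from Eaton and Livesey's calculation of Picard groups of blocks~\cite[\S4]{el20}. They first use representation theory to show that a Morita equivalence respects the characters of the quotient by a normal $p$-subgroup. They then apply Weiss' criterion to the fixed points of that subgroup on the bimodule. Here the normal $p$-subgroup is a $p$-adic congruence subgroup, and the bimodule is the completed group algebra, with $\Gamma$ acting on one side and $H$ on the other.

Throughout, $n\geq 3$. Write $\Gamma(m)$ for the kernel of $SL_n(\ZZ)\to SL_n(\ZZ/m\ZZ)$. For $m\geq 3$ this group is torsion-free, and we identify it with its image in $PSL_n(\ZZ)$. The following combines Theorems~\ref{thm:index}, \ref{thm:psl} and~\ref{thm:cong}.

\begin{thm}\label{thm:main}
Let $F$ be a field of characteristic zero and let $H$ be any group.
\begin{enumerate}[(i)]
\item If $FH\cong F\Gamma$ for a subgroup $\Gamma$ of finite index in $PSL_n(\ZZ)$, then $H$ is isomorphic to a subgroup of finite index in $PSL_n(\ZZ)$.
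\item If $FH\cong F[PSL_n(\ZZ)]$, then $H\cong PSL_n(\ZZ)$.
\item If $\ZZ H\cong\ZZ\Gamma(m)$, where $m\geq 3$, then $H\cong\Gamma(m)$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not know whether $H\cong\Gamma$ always holds in (i), and we do not treat $SL_n(\ZZ)$ for even $n$. The result does not extend to all groups containing $\Gamma$ with finite index, since $\Gamma\times C_4$ and $\Gamma\times C_2\times C_2$ have isomorphic complex group algebras.
\end{rem}

Passing to the field of fractions gives:

\begin{cor}
The groups $PSL_n(\ZZ)$, and in particular the groups $SL_n(\ZZ)$ with $n$ odd, are determined among all groups by their group rings over any integral domain of characteristic zero.
\end{cor}

\begin{rem}\label{rem:connes}
Theorem~\ref{thm:main} is an algebraic counterpart of Connes' rigidity conjecture~\cite{co94}. That conjecture is false for general groups with property (T), see~\cite{zh26}, while a proof for lattices has been announced by OpenAI~\cite{oa26}; see also~\cite{ck26}. These results concern von Neumann algebras. An isomorphism of group algebras is not assumed to preserve the involution, the trace or any norm, so it does not evidently extend to the von Neumann algebras. We make no use of~\cite{oa26}.
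\end{rem}

Knowing the finite quotients of $H$ would not by itself finish the proof, because one meets the problem of Grothendieck rigidity for arithmetic groups (see~\cite{bk26}). We avoid this by using Hochschild homology to find commuting unipotent elements in $H$.

Section~\ref{sec:background} collects the results we need on arithmetic groups and group algebras. In Section~\ref{sec:finite} we show that a module on which $\Gamma$ acts through a finite quotient has the same property for every group basis. In Section~\ref{sec:weiss} we combine this with Weiss' criterion and prove part (i) of Theorem~\ref{thm:main}. Parts (ii) and (iii) are proved in Section~\ref{sec:exact}.

\section{Group bases and arithmetic groups}\label{sec:background}

Let $Z$ be the centre of $SL_n(\ZZ)$, which has order $\gcd(n,2)$. From now on $\Gamma$ is a subgroup of finite index in $PSL_n(\ZZ)$, and $\tilde\Gamma$ is its preimage in $SL_n(\ZZ)$. We begin by changing the coefficient ring.

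\begin{lem}\label{lem:special}
Suppose that $FH\cong F\Gamma$, where $F$ is a field of characteristic zero. Then $H$ is finitely generated, and is isomorphic to a group basis of $R\Gamma$ for some finitely generated subring $R$ of $\overline{\QQ}\subset\CC$.
\end{lem}

\begin{proof}
Dividing each element of $H$ by its augmentation, we may take $H$ to be a group basis of $F\Gamma$. Fix a finite symmetric generating set of $\Gamma$. The elements of $H$ needed to express these generators generate a subgroup which spans $F\Gamma$, and so they generate $H$. Choose a finite symmetric generating set of $H$ also, and let $R_0\subseteq F$ be the subring generated by the coefficients of each generating set in the other basis. Then $H$ is a group basis of $R_0\Gamma$. By the Nullstellensatz there is a ring homomorphism $R_0\to\overline{\QQ}$. Take $R$ to be its image.
\end{proof}

For such a ring $R$, call a prime $p$ \emph{good} if every embedding $R\to\overline{\QQ}_p$ takes values in the valuation ring. Almost all primes are good, and all are good if $R=\ZZ$.

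Write $V_\lambda$ for the simple rational $SL_n(\CC)$-module of highest weight $\lambda$. The next theorem is due to Bass, Milnor and Serre~\cite{bms67}; for this form of (b) see also~\cite{ll08}.

\begin{thm}\label{thm:bms}
Let $\Delta$ be a subgroup of finite index in $SL_n(\ZZ)$.
\begin{enumerate}[(a)]
\item $\Delta$ contains some $\Gamma(m)$. Hence its profinite completion is its closure in $\prod_q SL_n(\ZZ_q)$, where $q$ runs over the primes.
\item Every finite-dimensional $\CC\Delta$-module is semisimple. The simple ones are the modules $V_\lambda\otimes W$, where $W$ is simple and $\Delta$ has finite image on $W$. Such a module determines $\lambda$ and the isomorphism type of $W$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:dim}
If $\lambda\neq 0$ lies in the root lattice, then $\dim V_\lambda\geq n^2-1$.
\end{lem}

\begin{proof}
Zero and the $n^2-n$ roots are weights of $V_\lambda$. If $\lambda$ is a root, then $V_\lambda$ is the adjoint module. Otherwise the Weyl group orbit of $\lambda$ supplies at least $n$ further weights.
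\end{proof}

A \emph{transvection} is a unipotent matrix $t$ with $t-1$ of rank one. A unipotent matrix is \emph{regular} if it has a single Jordan block. We quote Venkataramana's theorem~\cite{ve87} in the form given in~\cite[\S2]{gm16}.

\begin{thm}\label{thm:venky}
Let $\Delta\leq SL_n(\ZZ)$ be Zariski dense. If $\Delta$ contains a transvection $t$ and a unipotent element $u$ with $\langle t,u\rangle\cong\ZZ^2$, then $\Delta$ has finite index.
\end{thm}

\begin{cor}\label{cor:venky}
Let $\Delta\leq SL_n(\ZZ)$ be Zariski dense. If $\Delta$ contains a regular unipotent element $u$ such that the abelian group $C_\Delta(u)$ has torsion-free rank at least $n-1$, then $\Delta$ has finite index.
\end{cor}

\begin{proof}
The centraliser of $u$ in $SL_n(\ZZ)$ is isomorphic to $Z\times\ZZ^{n-1}$, so $C_\Delta(u)$ has finite index in it. Hence $\Delta$ contains a nontrivial power $t$ of the transvection $1+(u-1)^{n-1}$. Since $n\geq 3$, we have $\langle t,u\rangle\cong\ZZ^2$.
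\end{proof}

We write $\cO$ for the ring of integers of a finite extension of $\QQ_p$ (or of $\QQ_\ell$), and $k$ for its residue field. For a profinite set $\Omega$, write $\cO[[\Omega]]$ for the module of $\cO$-valued measures on $\Omega$. When $\Omega$ is a profinite group this is the completed group algebra. If $\hat\Gamma$ is the profinite completion of $\Gamma$, then $\cO[[\hat\Gamma]]$ is the completion of the ring $\cO\Gamma$ with respect to its ideals of finite index. Consequently $\cO[[\hat H]]=\cO[[\hat\Gamma]]$ for every group basis $H$ of $\cO\Gamma$.

Finally, for any group $H$ there is a decomposition of Hochschild homology
\begin{equation}\label{eq:hh}
\HH_j(\cO H)=\bigoplus_h H_j(C_H(h),\cO),
\end{equation}
where $h$ runs over representatives of the conjugacy classes~\cite{bu85}. A group homomorphism $\psi$ sends the summand of $h$ to that of $\psi(h)$, by the map it induces on centralisers. Inner automorphisms of an algebra act trivially on its Hochschild homology.

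\section{Modules with finite image}\label{sec:finite}

In this section and the next, $H$ is a finitely generated group basis of $R\Gamma$, with $R$ as in Lemma~\ref{lem:special}. Put $A=\CC\Gamma=\CC H$. By a \emph{module} we mean a finite-dimensional $A$-module. There are two tensor products of modules. We write $W\otimes X$ for the one on which $\Gamma$ acts diagonally, and $W*X$ for the one on which $H$ acts diagonally. Both have the same trivial module $\CC$.

Let $\ell$ be a good prime and identify $\CC$ with $\overline{\QQ}_\ell$ as fields. By Theorem~\ref{thm:bms}(b), any finitely many modules have $\Gamma$-stable $\cO$-forms for a suitable $\cO\supseteq R$. These lattices are also $H$-stable, since $\cO\Gamma=\cO H$, and $\cO[[\hat\Gamma]]=\cO[[\hat H]]$ acts on them by continuity. We compare the two tensor products using the central idempotents of this ring.

In the next two lemmas $U$ is a module, $\bS$ is the Zariski closure of the image of $H$ in $GL(U)$, and we assume that the identity component $\bS^\circ$ has trivial centraliser in $\bS$. Every rational $\bS$-module is then a module in the above sense.

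\begin{lem}\label{lem:link}
Let $W$ be a simple module on which $\Gamma$ has finite image, and let $X$ be a rational $\bS$-module. Then every simple summand of $W*X$ has the form $V_\lambda\otimes W$ with $\lambda$ in the root lattice.
\end{lem}

\begin{proof}
Let $Y$ be a simple summand, and write $Y=V_\lambda\otimes W'$ as a $\tilde\Gamma$-module. Choose $m$ such that $\Gamma(m)$ lies in $\tilde\Gamma$ and acts trivially on $W$ and $W'$. Choose a good prime $\ell\equiv 1\pmod n$ not dividing $m|SL_n(\ZZ/m\ZZ)|$. The profinite completion of $\tilde\Gamma$ is
\[
K\times\prod_{q\nmid m}SL_n(\ZZ_q),
\]
where $K$ is an open subgroup of $\prod_{q\mid m}SL_n(\ZZ_q)$ and has order prime to $\ell$. It acts on $W$ and $W'$ through $K$, and on $V_\lambda$ through $SL_n(\ZZ_\ell)$. The centre $\mu$ of $SL_n(\ZZ_\ell)$ has order $n$.

As $K\times\mu$ is a pro-$\ell'$ group, its simple module $W$, with $\mu$ acting trivially, has a central idempotent in $\cO[[K\times\mu]]$. Let $e$ be the image of this idempotent in $\cO[[\hat\Gamma]]$. Then $e$ is central and acts as the identity on $W$. It annihilates $Y$ unless $W'\cong W$ and $\mu$ acts trivially on $V_\lambda$, and the latter means that $\lambda$ is in the root lattice. So it suffices to show that $e$ acts as the identity on $W*X$.

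Choose stable lattices in $W$, $U$ and $X$, and denote their reductions to $k$ by bars. Let $L$ be the $\ell$-adic closure of the image of $H$ in $GL(W)\times GL(U)\times GL(X)$. The second component of an element of $L$ lies in $\bS$ and determines the third. Let $L_1$ be the kernel of the action of $L$ on $\bar W\oplus\bar U\oplus\bar X$, an open normal pro-$\ell$ subgroup. It contains the image of a subgroup of finite index in $H$, so the Zariski closure of its projection to $\bS$ contains $\bS^\circ$. Hence $C_L(L_1)$ acts trivially on $X$.

By compactness there is an open normal subgroup $L_2\leq L_1$ of $L$ such that $C=C_{L/L_2}(L_1/L_2)$ acts trivially on $\bar X$. The image $\bar e$ of $e\in\cO[[\hat H]]$ in $k[L/L_2]$ is a central idempotent. Since $L_1/L_2$ is a normal $\ell$-subgroup, $\bar e$ lies in $kC$ (see~\cite[Theorem 6.2.6]{li18}). Therefore it acts on $\bar W\otimes_k\bar X$ as $\bar e\otimes 1$, which is the identity. An idempotent which is the identity on the reduction of a lattice is the identity on the lattice.
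\end{proof}

\begin{lem}\label{lem:growth}
We have $\dim\bS\leq n^2-1$.
\end{lem}

\begin{proof}
Let $X=\CC\oplus U$ and let $X_r=X*\cdots*X$, with $r\geq1$ factors. Let $d_r$ be the dimension of the image of $A$ in $\End(X_r)$. This equals the dimension of the space of functions on $\bS$ given by polynomials of degree at most $r$ in the matrix entries on $U$. Hence $d_r\geq cr^{\dim\bS}$ for some $c>0$. By Lemma~\ref{lem:link} with $W=\CC$, we also have $d_r=\sum(\dim V_\lambda)^2$, summed over the distinct $V_\lambda$ occurring in $X_r$.

Choose $g\in\tilde\Gamma$ with eigenvalues $t_1,\ldots,t_n$ satisfying $|t_1|\geq\cdots\geq|t_n|$ and $|t_1|>1$. As $\det g=1$, we have $|t_1\cdots t_i|>1$ for $1\leq i<n$. Write the image of $g$ in $A$ as a finite sum $\sum a_hh$ with $h\in H$, and fix a Hermitian norm on $X$. The operator norm of $g$ on $X_r$ is at most $\sum|a_h|\,\|h\|_X^r\leq C^r$, for a constant $C$.

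If $\lambda$ has coordinates $\lambda_1,\ldots,\lambda_{n-1}$ with respect to the fundamental weights, then $\prod_i(t_1\cdots t_i)^{\lambda_i}$ is an eigenvalue of $g$ on $V_\lambda$. So $\lambda_i=O(r)$ for all $i$ whenever $V_\lambda$ occurs in $X_r$. There are $O(r^{n-1})$ such weights, and for each of them $\dim V_\lambda=O(r^{n(n-1)/2})$ by Weyl's formula. Thus $d_r=O(r^{n^2-1})$.
\end{proof}

The following is our substitute for the invariance of the characters of a quotient in~\cite[\S4]{el20}.

\begin{prop}\label{prop:finite}
For every finite quotient $\bar\Gamma$ of $\Gamma$, the image of $H$ in $R\bar\Gamma$ is finite.
\end{prop}

\begin{proof}
It suffices to show that $H$ has finite image on each simple $\CC\bar\Gamma$-module $W$. Let $\bT$ be the Zariski closure of this image in $GL(W)$. It is reductive, since $W$ is simple.

We first show that $\bT^\circ$ is semisimple, by an argument familiar from the theory of rigid groups~\cite{blmm02}. If it is not, then a subgroup of finite index in $H$ has Zariski dense image in a nontrivial torus, and so maps onto $\ZZ$. Inducing its linear characters to $H$ produces uncountably many simple modules. But by Theorem~\ref{thm:bms} there are only countably many.

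Let $U$ be the Lie algebra of $\bT$, and suppose that $U\neq0$. The Zariski closure $\bS$ of $H$ in $GL(U)$ is the adjoint image of $\bT$. It consists of automorphisms of the semisimple Lie algebra $U$, and $\bS^\circ$ is the group of inner automorphisms. So $C_{\bS}(\bS^\circ)=1$, and Lemma~\ref{lem:growth} gives $\dim U=\dim\bS\leq n^2-1$.

The action of $U$ on $W$ is a nonzero module homomorphism $W*U\to W$. Hence $W*U\cong W\oplus Y$ with $\dim Y\leq(n^2-2)\dim W$. By Lemmas~\ref{lem:link} and~\ref{lem:dim}, a simple summand of $Y$ not isomorphic to $W$ would have dimension at least $(n^2-1)\dim W$. So $W*U$ is a direct sum of copies of $W$, for $H$ and therefore for $\bT$. The finite set of weights of $\bT^\circ$ on $W$ is then closed under adding roots, which is impossible. Thus $U=0$ and $\bT$ is finite.
\end{proof}

\section{Group bases of completed group algebras}\label{sec:weiss}

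Weiss proved the following over $\ZZ_p$ in~\cite{we88}. For the version over $\cO$ see~\cite[Theorem 1.1]{msz20}.

\begin{prop}[Weiss' criterion]\label{prop:weiss}
Let $P$ be a normal subgroup of a finite $p$-group $S$, and let $M$ be an $\cO S$-lattice of finite rank. If $M$ is free over $\cO P$ and its $P$-fixed points form a permutation $\cO S$-module, then $M$ is a permutation $\cO S$-module.
\end{prop}

We deduce a profinite analogue of the theorem of Roggenkamp and Scott on finite groups with a self-centralising normal $p$-subgroup (see~\cite{hk02}). The orbit counting in the second step of the proof is that used by Coleman~\cite{co64} and, for completed group algebras, by Ardakov~\cite{ar04}.

\begin{prop}\label{prop:conj}
Let $G$ be a profinite group with an open pro-$p$ subgroup, in which every open subgroup has trivial centraliser. Let $H_0$ be a group of units of augmentation one in $\Lambda=\cO[[G]]$. Suppose that the $\cO$-span of $H_0$ is dense, and that $H_0$ has finite image in $\cO[G/N]$ for every open normal subgroup $N$. Then there is a unit $w\in\Lambda$ such that $wH_0w^{-1}$ is a dense subgroup of $G$.
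\end{prop}

\begin{proof}
Fix an open normal pro-$p$ subgroup $P$ of $G$, of index $r$. The closure $L$ of $H_0$ in $\Lambda$ is a profinite group with the same image as $H_0$ in each $\cO[G/N]$. Let $Q$ be the kernel of $L\to\cO[G/P]^\times$. It is open in $L$. For $N\leq P$ its image $Q_N$ in $\cO[G/N]$ is a finite group of units congruent to $1$ modulo the Jacobson radical. So $Q_N$ is a $p$-group, and $Q$ is pro-$p$.

\emph{Step 1: a permutation basis.} For $N\leq P$, let $(P/N)\times Q_N$ act on $M=\cO[G/N]$ by left and right multiplication. Then $M$ is free over $\cO[P/N]$. Its $P$-fixed points are isomorphic to $\cO[G/P]$, on which $Q$ acts trivially. By Proposition~\ref{prop:weiss}, $M$ has a basis permuted by $(P/N)\times Q_N$. The group $P/N$ acts freely on this basis. The orbit sums are fixed by $Q$, so each $P$-orbit is stable under $Q$. Hence $M$ has a left $\cO[P/N]$-basis $b_1,\ldots,b_r$ with $b_iQ\subseteq Pb_i$ for all $i$.

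The $r$-tuples with this property form a nonempty compact set, and these sets form an inverse system as $N$ varies. We obtain a left $\cO[[P]]$-basis $b_1,\ldots,b_r$ of $\Lambda$ and continuous homomorphisms $\phi_i:Q\to P$ such that
\[
b_iy=\phi_i(y)b_i\qquad(y\in Q).
\]
Put $\Omega=\bigsqcup_iPb_i$, so that $\Lambda=\cO[[\Omega]]$. Since $L$ has dense span and $|L:Q|$ is finite, the module $\cO[[\Omega/Q]]$ of right $Q$-coinvariants of $\Lambda$ is finitely generated over $\cO$. Thus $\Omega/Q=\bigsqcup_iP/\phi_i(Q)$ is finite, and each $\phi_i$ has open image.

\emph{Step 2: recognising the basis.} By a \emph{germ} we mean a continuous homomorphism with open image from an open subgroup of $L$ to $G$, where two are identified if they agree on an open subgroup. The group $G$ acts on germs by conjugation, and this action is free by the hypothesis on centralisers. For a germ $\phi$ put
\[
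\Lambda_\phi=\{x\in\Lambda: xy=\phi(y)x\text{ for all $y$ in some open subgroup of $L$}\}.
\]
For $g\in G$ and $l\in L$ we have $g\Lambda_\phi=\Lambda_{{}^g\phi}$ and $\Lambda_\phi l=\Lambda_{\phi'}$, where $\phi'(y)=\phi(lyl^{-1})$.

To $\omega=gb_i\in\Omega$, with $g\in P$, attach the germ $\phi_\omega={}^g\phi_i$. Then $\omega\in\Lambda_{\phi_\omega}$. The set $\Omega_\phi=\{\omega:\phi_\omega=\phi\}$ meets each $Pb_i$ at most once, so is finite. We claim that it is an $\cO$-basis of $\Lambda_\phi$.

Let $x\in\Lambda_\phi$. A small enough open subgroup $T\leq Q$ acts on $\Omega$ by $y\cdot\omega=\phi(y)\omega y^{-1}$ and preserves the measure $x$. The points with finite orbit are exactly those of $\Omega_\phi$. Let $\Omega'$ be an open and closed subset disjoint from $\Omega_\phi$. Shrinking $T$, we may assume that it preserves $\Omega'$. Then $\Omega'$ is an inverse limit of finite quotient $T$-sets. Since it has no finite orbits, compactness shows that for every $a$ one of these finite sets has all its orbits of length at least $p^a$. The lengths are powers of $p$, and $x$ is constant on each orbit, so $x(\Omega')\in p^a\cO$. Hence $x(\Omega')=0$. So $x$ is supported on $\Omega_\phi$, and the claim follows.

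\emph{Step 3: counting orbits.} Let $\mathcal X$ be the set of germs $\phi$ with $\Lambda_\phi\neq0$. By the claim, $\omega\mapsto\phi_\omega$ is a $P$-equivariant surjection $\Omega\to\mathcal X$. Now $\Omega$ consists of $r$ free $P$-orbits. On the other hand $\mathcal X$ is a nonempty union of free $G$-orbits, each of which consists of $r$ free $P$-orbits. So $\mathcal X$ is a single $G$-orbit and the map is a bijection.

Put $w=b_1$. We have shown that every nonzero $\Lambda_\phi$ equals $\cO gw$ for some $g\in G$. In particular $\Omega\subseteq\Lambda w$, so $\Lambda w=\Lambda$. As $\Lambda$ is a profinite ring, $w$ is a unit. For $l\in L$ the element $wl$ lies in some $\Lambda_\phi$, so $wlw^{-1}=cg$ with $c\in\cO$ and $g\in G$. Comparing augmentations gives $c=1$. Thus $wLw^{-1}$ is a closed subgroup of $G$ with dense span in $\Lambda$, and so equals $G$.
\end{proof}

We return to the group basis $H$ of $R\Gamma$. For a prime $p$, let $\tilde G$ be the closure of $\tilde\Gamma$ in $SL_n(\ZZ_p)$ and let $G$ be its image in $PGL_n(\QQ_p)$. Call $p$ \emph{admissible} if it is good and the only scalar matrices in $\tilde G$ are those in $Z$, so that $G=\tilde G/Z$. Every good odd prime $p\equiv-1\pmod n$ is admissible, since then $\gcd(n,p-1)=\gcd(n,2)$.

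Fix an admissible prime $p$ and an embedding $R\subseteq\cO$. As $\Gamma$ embeds in $G$, we have $H\subset\cO\Gamma\subset\cO[[G]]$.

\begin{prop}\label{prop:embed}
There is a unit $w\in\cO[[G]]$ such that $H'=wHw^{-1}$ has the following properties.
\begin{enumerate}[(a)]
\item $H'$ is a dense subgroup of $G$.
\item $H'$ and $\Gamma$ meet the same conjugacy classes of $G$.
\item $H'$ contains a $G$-conjugate of a regular unipotent element of $\Gamma$, whose centraliser in $H'$ is abelian of torsion-free rank at least $n-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Open subgroups of $G$ are Zariski dense in $PGL_n$, and so have trivial centraliser. The span $\cO\Gamma$ of $H$ is dense in $\cO[[G]]$. By Proposition~\ref{prop:finite} we may apply Proposition~\ref{prop:conj}.

(b) Let $h=\sum a_gg\in H$, a finite sum over $g\in\Gamma$. A locally constant class function $f:G\to\cO$ extends to a continuous trace on $\cO[[G]]$, so $f(whw^{-1})=\sum a_gf(g)$. Elements of $G$ which are not conjugate remain so in some finite quotient. If $whw^{-1}$ were conjugate to none of the $g$ occurring, we could therefore choose $f$ to make this equation read $1=0$. The converse follows in the same way, by expressing an element of $\Gamma$ in the basis $H$.

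(c) Let $u\in\Gamma$ be the image of a regular unipotent element of $\tilde\Gamma$. The logarithm identifies its centraliser in $PGL_n(\QQ_p)$ with $\QQ_p^{n-1}$. So $C_\Gamma(u)\cong\ZZ^{n-1}$ and $C_G(u)\cong\ZZ_p^{n-1}$, and the inclusion between them is given by a matrix with nonzero determinant $\delta\in\ZZ_p$. Let $\xi$ be the fundamental class in $H_{n-1}(C_\Gamma(u),\cO)$, regarded as an element of $\HH_{n-1}(\cO\Gamma)$ by~(\ref{eq:hh}).

We claim that $\xi$ has nonzero image in $\HH_{n-1}(\cO[G/N])$ for all sufficiently small open normal subgroups $N$. Choose $a$ with $\delta\notin p^a\ZZ_p$. Since $C_G(u)=\varprojlim C_{G/N}(uN)$, the projection $C_G(u)\to(\ZZ/p^a\ZZ)^{n-1}$ factors through $C_{G/N}(uN)$ for all small $N$. The cup product of the $n-1$ coordinate functions is then a class in $H^{n-1}(C_{G/N}(uN),\cO/p^a\cO)$. Its value on the image of $\xi$ is $\pm\delta\neq0$, which proves the claim.

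Now apply~(\ref{eq:hh}) to the basis $H$ of the same algebra. This gives a finite sum $\xi=\sum_j\xi_j$ with $0\neq\xi_j\in H_{n-1}(C_H(h_j),\cO)$. The algebra homomorphism $\cO H\to\cO[G/N]$ differs by an inner automorphism from the one induced by the group homomorphism $h\mapsto whw^{-1}N$. So the image of $\xi_j$ lies in the summand of $wh_jw^{-1}N$, whereas the image of $\xi$ is a nonzero element of the summand of $uN$. Hence for all small $N$ some $wh_jw^{-1}$ is conjugate to $u$ modulo $N$. As there are finitely many $j$, one of them is conjugate to $u$ in $G$.

For this $j$ the group $C=C_H(h_j)$ embeds in $C_G(u)$, so is torsion-free abelian. Then $(\bigwedge^{n-1}C)\otimes\cO=H_{n-1}(C,\cO)\neq0$, and $C$ has rank at least $n-1$.
\end{proof}

\begin{thm}\label{thm:index}
Let $F$ be a field of characteristic zero and suppose that $FH\cong F\Gamma$. Then $H\cong\Delta/Z$, where $\Delta$ is a subgroup of finite index in $SL_n(\ZZ)$ containing $Z$. Moreover $\Delta$ and $\tilde\Gamma$ have the same set of characteristic polynomials.
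\end{thm}

\begin{proof}
By Lemma~\ref{lem:special} we may apply Proposition~\ref{prop:embed}. Let $\tilde H$ be the preimage of $H'$ in $\tilde G$. It is dense in $\tilde G$, hence Zariski dense in $SL_n$. By (b), $\tilde H$ and $\tilde\Gamma$ meet the same conjugacy classes of $\tilde G$. So they have the same characteristic polynomials, and in particular $\tilde H$ has integral traces.

We now use a standard argument (compare~\cite{ba80}). Choose a basis of $M_n(\QQ_p)$ inside $\tilde H$. The $\ZZ$-span $B$ of $\tilde H$ lies in the $\ZZ$-span of the dual basis for the trace form. Thus $B$ is a ring, free of rank $n^2$ over $\ZZ$, with $B\otimes\QQ_p=M_n(\QQ_p)$. By (c), $\tilde H$ contains a regular unipotent element $u$ whose centraliser has rank at least $n-1$. The element $t=(u-1)^{n-1}$ of $B$ is a matrix of rank one. So $Bt$ is an $\tilde H$-stable $\ZZ$-form of $M_n(\QQ_p)t\cong\QQ_p^n$. Hence $\tilde H$ is conjugate in $GL_n(\QQ_p)$ to a subgroup $\Delta$ of $SL_n(\ZZ)$. By Corollary~\ref{cor:venky}, $\Delta$ has finite index.
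\end{proof}

\section{The full lattice and the principal congruence subgroups}\label{sec:exact}

It remains to identify a subgroup of finite index, which we do one prime at a time. For a prime $q$ and $a\geq0$, let $S_q^a$ be the kernel of $SL_n(\ZZ_q)\to SL_n(\ZZ/q^a\ZZ)$. For $a\geq1$ we identify $S_q^a/S_q^{a+1}$ with $\mathfrak{sl}_n(\FF_q)$. We record two standard facts.

\begin{lem}\label{lem:local}
\begin{enumerate}[(a)]
\item Let $a\geq1$. A closed subgroup of $S_q^a$ which maps onto $S_q^a/S_q^{2a}$ is equal to $S_q^a$.
\item Let $m=\prod_qq^{a_q}\geq1$, and let $\Delta$ have finite index in $\Gamma(m)$. If $\Delta$ is dense in $S_q^{a_q}$ for every prime $q$, then $\Delta=\Gamma(m)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The subgroup covers $S_q^j/S_q^{j+1}$ for $a\leq j<2a$. For $j\geq2a$, commutators between the layers indexed by $a$ and $j-a$ give the Lie bracket, with values in the layer indexed by $j$. Since the Lie algebra $\mathfrak{sl}_n(\FF_q)$ is perfect, every layer is covered, by induction.

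(b) The only finite simple quotient of $S_q^a$ is $PSL_n(\FF_q)$ if $a=0$, and $C_q$ if $a\geq1$. So the groups $S_q^{a_q}$ for distinct $q$ have no simple quotient in common. By Goursat's lemma $\Delta$ is dense in their product, which is the closure of $\Gamma(m)$. Now apply Theorem~\ref{thm:bms}(a).
\end{proof}

\subsection{The group $PSL_n(\ZZ)$}

\begin{prop}\label{prop:charpoly}
Let $q$ be a prime and $K$ a closed subgroup of $SL_n(\ZZ_q)$. Suppose that every monic polynomial of degree $n$ over $\ZZ_q$ with constant term $(-1)^n$ is the characteristic polynomial of an element of $K$. Then $K=SL_n(\ZZ_q)$.
\end{prop}

\begin{proof}
Let $\bar K$ be the image of $K$ in $SL(V)$, where $V=\FF_q^n$. We first show that $\bar K$ is transitive on the lines of $V$.

By hypothesis we may identify $V$ with $\FF_{q^n}$ so that $\bar K$ contains multiplication by a generator $s$ of the group of elements of norm one. Also $\bar K$ contains an element $s'$ whose characteristic polynomial is the product of a linear factor and a primitive polynomial of degree $n-1$. Let $V=V_1\oplus V_2$ be the corresponding decomposition, with $V_1$ a line. Then $\langle s'\rangle$ is transitive on the set $D$ of lines in $V_2$.

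The lines of $V$ form the group $\FF_{q^n}^\times/\FF_q^\times$, and the orbits of $\langle s\rangle$ are the cosets of its subgroup of index $d=\gcd(n,q-1)$. The set $D$ is a Singer difference set in this group, so $|\sum_{x\in D}\eta(x)|=q^{(n-2)/2}$ for every nontrivial character $\eta$. By orthogonality, $D$ meets every coset provided that
\[
|D|=1+q+\cdots+q^{n-2}>(d-1)q^{(n-2)/2}.
\]
For $n=3$ this holds as $q+1>2\sqrt q$. For $n\geq4$ it holds as $d-1<q\leq q^{(n-2)/2}$. So $\bar K$ is transitive on lines.

Next we find a transvection in $\bar K$. Consider the polynomial $\bar f=(x-\epsilon)^2f_1$ over $\FF_q$, chosen as follows. If $n\geq4$, take $\epsilon=1$ and $f_1$ irreducible of degree $n-2$ with roots of norm one. If $n=3$, take $\epsilon=-1$ and $f_1=x-1$. Lift $\bar f$ to a monic polynomial $f$ over $\ZZ_q$ with constant term $(-1)^n$. Adding $qx$ if necessary, we may assume that $f(\epsilon)\notin q^2\ZZ_q$. Let $g\in K$ have characteristic polynomial $f$. Then $\det(\epsilon-g)$ has valuation one, so the $\epsilon$-eigenspace of the reduction $\bar g$ is a line. Hence the unipotent part of $\bar g$ is a transvection, unless $(n,q)=(3,2)$, in which case $\bar g^2$ is one.

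By transitivity, $\bar K$ contains a transvection $t$ with $(t-1)V=V_1$. These transvections, together with $1$, form a group isomorphic to $\Hom(V/V_1,V_1)$, which is a simple $\FF_q\langle s'\rangle$-module. As $q$ is prime, they all lie in $\bar K$. By transitivity again, $\bar K$ contains every transvection, and so $\bar K=SL_n(\FF_q)$.

Let $M\leq\mathfrak{sl}_n(\FF_q)$ be the image of $K\cap S_q^1$. It is an $SL_n(\FF_q)$-submodule. The characteristic polynomial of $s$ has $q^{n-1}$ monic lifts modulo $q^2$ with constant term $(-1)^n$. Each is realised by an element of $K$, which after conjugation in $K$ we may assume reduces to $s$. (The determinant is surjective on the centraliser of $s$ in $GL(V)$.) Hence $|M|\geq q^{n-1}>q$, and $M$ does not consist of scalars.

The quotient of $\mathfrak{sl}_n(\FF_q)$ by its scalar matrices is a simple module, so $M$ maps onto it. Writing $E_{ij}$ for the matrix units, $M$ therefore contains
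\[
(1+E_{12})E_{23}(1+E_{12})^{-1}-E_{23}=E_{13}.
\]
The conjugates of $E_{13}$ span $\mathfrak{sl}_n(\FF_q)$, so $M=\mathfrak{sl}_n(\FF_q)$. By Lemma~\ref{lem:local}(a), $K$ contains $S_q^1$.
\end{proof}

\begin{thm}\label{thm:psl}
Let $F$ be a field of characteristic zero. If $FH\cong F[PSL_n(\ZZ)]$, then $H\cong PSL_n(\ZZ)$.
\end{thm}

\begin{proof}
Write $H\cong\Delta/Z$ as in Theorem~\ref{thm:index}. Every monic integral polynomial of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of an element of $SL_n(\ZZ)$, namely its companion matrix, and hence of an element of $\Delta$. By compactness, the closure of $\Delta$ in $SL_n(\ZZ_q)$ satisfies the hypothesis of Proposition~\ref{prop:charpoly} for every prime $q$. So $\Delta=SL_n(\ZZ)$, by Lemma~\ref{lem:local}(b) with $m=1$.
\end{proof}

\subsection{The groups $\Gamma(m)$}

Over $\ZZ$ every prime is good, so Weiss' criterion can be applied at a prime dividing the level.

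\begin{thm}\label{thm:cong}
Let $m\geq3$, and let $\rho:\ZZ\Gamma(m)\to M_n(\ZZ)$ be the natural representation. Then $\rho$ maps every group basis $H$ of $\ZZ\Gamma(m)$ isomorphically onto $\Gamma(m)$.
\end{thm}

\begin{proof}
The group $H$ is finitely generated, by Lemma~\ref{lem:special}. Write $m=\prod_qq^{a_q}$, and choose a prime $p$ with $p^{a_p}\geq3$. The group $S_p^{a_p}$ contains no nontrivial scalars. So $p$ is admissible for $\Gamma=\Gamma(m)$, and we may identify $G$ with $S_p^{a_p}$.

Let $w$ be as in Proposition~\ref{prop:embed}, with $\cO=\ZZ_p$. The representation $\rho$ extends continuously to $\ZZ_p[[G]]$, and is the inclusion on $G$. Thus
\[
\rho(h)=\rho(w)^{-1}(whw^{-1})\rho(w)\qquad(h\in H).
\]
So $\rho$ is injective on $H$, and $\Delta=\rho(H)$ is a subgroup of $SL_n(\ZZ)$ which is conjugate to $H'$ in $GL_n(\QQ_p)$. By Proposition~\ref{prop:embed} and Corollary~\ref{cor:venky}, $\Delta$ has finite index and has the same characteristic polynomials as $\Gamma(m)$.

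Let $I$ be the augmentation ideal of $\ZZ\Gamma(m)$. Then $\rho(I)\subseteq mM_n(\ZZ)$, so $\Delta\leq\Gamma(m)$. The map $g\mapsto g-1$ embeds $\Gamma(m)/\Gamma(m^2)$ in the additive group $mM_n(\ZZ)/m^2M_n(\ZZ)$. The images of $\Gamma(m)$ and of $\Delta$ both coincide with the image of $\rho(I)$, because $I$ is spanned by the elements $g-1$ as $g$ runs over either group basis. Hence $\Delta\,\Gamma(m^2)=\Gamma(m)$. By Lemma~\ref{lem:local}(a), $\Delta$ is dense in $S_q^{a_q}$ for every $q\mid m$.

If $q\nmid m$, then $\Gamma(m)$ is dense in $SL_n(\ZZ_q)$. The closure of $\Delta$ therefore satisfies the hypothesis of Proposition~\ref{prop:charpoly}, and $\Delta$ is dense in $SL_n(\ZZ_q)$ too. By Lemma~\ref{lem:local}(b), $\Delta=\Gamma(m)$.
\end{proof}

\end{document}
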